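\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\one}{\mathbf 1}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esssup}{ess\,sup}
\allowdisplaybreaks

\begin{document}
\title[From supersolutions to solutions]{From supersolutions to solutions of nonlocal Lane--Emden equations on manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a connected Riemannian manifold of dimension $n>2\alpha$, where $0<\alpha\le1$. We consider positive weak solutions of the equation
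\[(-\Delta)^\alpha u=u^q\sigma\quad\text{in }M.\]
For $q\ge n/(n-2\alpha)$, and with no assumption on the geometry of $M$, we prove that every positive supersolution is a limit of positive solutions that are nowhere locally bounded. Hence the sharp criteria known for the inequality also decide the solvability of the equation. For large $q$ we construct solutions of finite energy in $\R^n$ and, when $\alpha=1$, in every bounded domain. Thus Pohozaev's non-existence theorem fails in the energy space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a connected Riemannian manifold of dimension $n$, with Riemannian measure $\mu$, geodesic distance $d$ and minimal heat kernel $p_t$. Fix $q>1$ and $\alpha\in(0,1]$ with $n>2\alpha$. This paper concerns the existence of positive solutions to the Lane--Emden \emph{equation}
\begin{equation}\label{eq-diff}
(-\Delta)^\alpha u=u^q\sigma\quad\text{on }M.
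\end{equation}
Throughout, $\sigma=\theta\mu$, where $\theta\in L^1_{\rm loc}(M)$ is continuous and positive on an open set $O$ with $\mu(M\setminus O)=0$. The main example is $\sigma=\mu$. Hardy--H\'enon weights are also allowed.

The Green kernel of $(-\Delta)^\alpha$ is
\[G(x,y)=\frac1{\Gamma(\alpha)}\int_0^\infty t^{\alpha-1}p_t(x,y)\,dt .\]
It is either identically infinite or finite off the diagonal. In the second case $(-\Delta)^\alpha$ is called transient. For a measure $\nu$ we write $G\nu=\int G(\cdot,y)\,d\nu(y)$, and we identify a function $f$ with the measure $f\mu$. As in the work of Gu, Huang and Sun \cite{GHS}, we pass to the integral forms
\begin{align}
u&=G(u^q\sigma),\label{eq-int}\\
u&\ge G(u^q\sigma).\label{ineq-int}
\end{align}

\begin{definition}\label{def-sol}
A \emph{positive solution} of \eqref{eq-int}, or of \eqref{ineq-int}, is a lower semi-continuous function $u:M\to(0,\infty]$ that is finite a.e.\ and satisfies the relation a.e. A \emph{supersolution} is a potential $v=G\nu\not\equiv\infty$ of a non-zero measure $\nu$ with $\nu\ge v^q\sigma$. The measure $\nu-v^q\sigma$ is called its \emph{defect}.
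\end{definition}

\begin{remark}\label{rem-def}
If $u$ is a positive solution of \eqref{ineq-int}, then $G(u^q\sigma)$ is a supersolution. Positive solutions of \eqref{eq-int} are the supersolutions without defect. They satisfy \eqref{eq-diff} in the sense of distributions, see Section \ref{sect-green}.
\end{remark}

The inequality \eqref{ineq-int} is by now well understood. The equation is harder, because \eqref{ineq-int} can be treated by comparison and \eqref{eq-int} cannot: monotone iteration from a small supersolution converges to zero. Our first main result shows that the two problems are nevertheless solvable together.

\begin{theorem}\label{thm-main}
Let $M$ be any connected Riemannian manifold, and assume that
\begin{equation}\label{cond-q}
q\ge\frac n{n-2\alpha}.
\end{equation}
Then the equation \eqref{eq-int} has a positive solution if and only if the inequality \eqref{ineq-int} has one. Moreover, every supersolution is the limit in $L^1_{\rm loc}(M)$ of a sequence of positive solutions of \eqref{eq-int}, each of which is essentially unbounded on every non-empty open set.
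\end{theorem}

\begin{remark}
Condition \eqref{cond-q} involves only the dimension of $M$, and it is optimal for the second assertion. Indeed, a potential lies in $L^s_{\rm loc}$ for all $s<n/(n-2\alpha)$, so for $q<n/(n-2\alpha)$ the usual bootstrap makes every solution locally bounded in $O$. For the first assertion it is essential to admit unbounded solutions. By Gidas and Spruck \cite{GiS}, the equation $-\Delta u=u^q$ has no positive classical solution in $\R^n$ when $q<(n+2)/(n-2)$.
\end{remark}

Explicit criteria are available under two standard hypotheses, each required for all balls $B=B(x,r)$ and all $f\in C^1(B)$:
\begin{gather}
\mu(B(x,2r))\le C\mu(B(x,r)),\tag{VD}\\
\inf_{a\in\R}\int_B|f-a|^2\,d\mu\le Cr^2\int_B|\nabla f|^2\,d\mu.\tag{PI}
\end{gather}

\begin{theorem}\label{thm-vol}
Let $M$ be complete and non-compact, and assume {\rm(VD)}, {\rm(PI)} and \eqref{cond-q}.
\begin{enumerate}
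\item For $\sigma=\mu$, the equation \eqref{eq-int} has a positive solution if and only if, for some $o\in M$,
\begin{equation}\label{cond-vol}
\int_1^\infty\frac{r^{2\alpha q-1}}{\mu(B(o,r))^{q-1}}\,dr<\infty .
\end{equation}
\item Let $\alpha<1$ and let $(-\Delta)^\alpha$ be transient. Put $R_o(r)=\int_r^\infty\frac{t^{2\alpha-1}\,dt}{\mu(B(o,t))}$. Then \eqref{eq-int} has a positive solution if and only if, for some $o\in M$ and $r_0>0$,
\begin{gather*}
\int_{r_0}^\infty R_o(r)^{q-1}\frac{\sigma(B(o,r))}{\mu(B(o,r))}\,r^{2\alpha-1}\,dr<\infty,\\
\sup_{x\in M,\ r>r_0}R_o(r)^{q-1}\int_0^\infty\frac{\sigma(B(x,s)\cap B(o,r))}{\mu(B(x,s))}\,s^{2\alpha-1}\,ds<\infty .
\end{gather*}
\end{enumerate}
\end{theorem}

Under a curvature assumption the restriction on $q$ disappears.

\begin{corollary}\label{cor-ric}
Let $M$ be complete and non-compact with non-negative Ricci curvature, and let $q>1$. Then $u=G(u^q)$ has a positive solution if and only if \eqref{cond-vol} holds.
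\end{corollary}

One might expect the flexibility in Theorem \ref{thm-main} to be confined to solutions of infinite energy. Indeed, Pohozaev's identity \cite{Po} excludes bounded solutions of the supercritical Dirichlet problem in a star-shaped domain, and each of its volume integrals makes sense for $u\in H_0^1\cap L^{q+1}$. Our second main result shows that this expectation is wrong.

\begin{theorem}\label{thm-energy}
There is $q_0=q_0(n,\alpha)$ such that the following holds for every $q\ge q_0$.
\begin{enumerate}
\item[(i)] The equation $(-\Delta)^\alpha u=u^q$ has infinitely many positive weak solutions in $\dot H^\alpha(\R^n)\cap L^{q+1}(\R^n)$.
\item[(ii)] Let $\alpha=1$ and let $\Omega\subset\R^n$ be any bounded domain, for example a ball. Then $-\Delta u=u^q$ has infinitely many positive weak solutions in $H_0^1(\Omega)\cap L^{q+1}(\Omega)$. They are bounded near $\partial\Omega$.
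\end{enumerate}
\end{theorem}

\begin{remark}
The solutions in (i) satisfy $\norm u_{\dot H^\alpha}^2=\int u^{q+1}$. Hence they violate the Pohozaev identity $\frac{n-2\alpha}2\norm u_{\dot H^\alpha}^2=\frac n{q+1}\int u^{q+1}$. In particular they are not stationary, that is, not critical under inner variations. Stationarity is the hypothesis of Pacard's partial regularity theorem \cite{Pa2}. We do not determine the least possible $q_0$, and we prove Theorem \ref{thm-energy} only in the Euclidean setting.
\end{remark}

We now compare these results with earlier work. For the inequality, the potential theoretic method goes back to Kalton and Verbitsky \cite{KV}. The criteria in Theorem \ref{thm-vol} were obtained for \eqref{ineq-int} by Grigor'yan, Sun and Verbitsky \cite{GSV} when $\alpha=1$, and in \cite{GHS} when $\alpha<1$. Non-existence under volume growth alone was studied by Grigor'yan and Sun \cite{GS}. Integral criteria of the type \eqref{cond-vol} were recently proved without (VD) and (PI), on graphs by Gu, Hao, Huang and Sun \cite{GHHS} and on manifolds by Qin and Sun \cite{QS}. Cheng \cite{Che} showed that \eqref{cond-vol} is necessary for $\alpha<1$ on every complete manifold. These criteria do not produce solutions of the equation.

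For the equation, the closest results are constructions of singular solutions in Euclidean domains. Pacard \cite{Pa1} prescribed the singular set for $q=n/(n-2)$ and studied weak limits of such solutions. Chen and Lin \cite{CL} treated an interval of exponents above this value, and Ao, Chan, Gonz\'alez and Wei \cite{ACGW} extended their result to $\alpha<1$. Mazzeo and Pacard \cite{MP} obtained solutions singular along submanifolds of codimension $k\ge3$ when $\frac k{k-2}<q<\frac{k+2}{k-2}$. This line of work disproved, in certain dimensions, a conjecture of Schoen and Yau \cite{SY} on the size of the singular set for $q=(n+2)/(n-2)$. These constructions glue model singular solutions, and each covers a bounded range of exponents. Theorem \ref{thm-main} covers the whole range \eqref{cond-q}, every order and every manifold. In particular it gives nowhere locally bounded solutions of the Yamabe equation and of its fractional analogue in all dimensions. We know of no earlier example of the kind given by Theorem \ref{thm-energy}. It is comparable to Rivi\`ere's finite energy, non-stationary harmonic maps \cite{Ri}.

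Our strategy is to remove the defect of a supersolution step by step. Cut the defect into small pieces, and concentrate each piece near a point without changing its mass. Away from these points the potential hardly changes. Near them it becomes so large that a fixed fraction of the piece is accounted for by the term $u^q\sigma$. The defect therefore decays geometrically. The pattern of this iteration is borrowed from convex integration \cite{DS}, in particular from its use of concentration \cite{MS}. No model solution and no linearized operator is needed.

For Theorem \ref{thm-energy} the heights of the new peaks must grow more slowly than the defect decays. The pieces can then no longer be taken arbitrarily small. Instead we use a large exponent to separate scales. Raising the height by a factor $1+\kappa$ shrinks the natural length scale exponentially in $q$. Peaks with a flat top, or with a ridge when $\alpha=1$, absorb a fraction of the defect that depends on neither $\kappa$ nor $q$.

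Section \ref{sect-green} contains the local estimates of the Green kernel, and Section \ref{sect-tools} two potential theoretic lemmas. Theorem \ref{thm-main} is proved in Section \ref{sect-main}, and its consequences are derived in Section \ref{sect-vol}. Section \ref{sect-energy} proves Theorem \ref{thm-energy}, using two explicit constructions given in Appendix \ref{app}. We write
\[\beta=n-2\alpha,\]
and $c,C$ denote positive constants that may change from line to line.

\section{The fractional Green kernel on manifolds}\label{sect-green}

If $G\equiv\infty$, then there are no supersolutions, and neither \eqref{eq-int} nor \eqref{ineq-int} has a positive solution. So we assume transience until the end of Section \ref{sect-main}. Let $Q_t$ be the semigroup generated by $-(-\Delta)^\alpha$. By subordination it has a symmetric sub-Markov kernel, and $G=\int_0^\infty Q_t\,dt$; see \cite[Section 2]{GHS}. The kernel $G$ is symmetric, positive and lower semi-continuous. Let $c_{n,\alpha}|x|^{-\beta}$ be the Riesz kernel of $\R^n$.

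\begin{lemma}\label{lem-green}
Let $K\subset M$ be compact.
\begin{enumerate}
\item[(a)] Uniformly in $x\in K$, we have $G(x,y)\,d(x,y)^\beta\to c_{n,\alpha}$ as $d(x,y)\to0$.
\item[(b)] For every $s>0$ there is $C$ such that $|\nabla_x\log G(x,y)|\le C$ for all $x\in K$ and all $y\in M$ with $d(x,y)\ge s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By the local parabolic Harnack inequality \cite{Mo} and transience, the integral $\int_1^\infty t^{\alpha-1}p_t(x,y)\,dt$ is locally bounded. The short time expansion of the heat kernel \cite[Chapter VI]{Cha} gives
\[p_t(x,y)=(4\pi t)^{-n/2}e^{-d(x,y)^2/4t}\bigl(1+O(t+d(x,y))\bigr)+O(1)\]
for $t\le1$, $x\in K$ and $y$ near $x$. Integration against $t^{\alpha-1}$ proves (a), since $n>2\alpha$.

(b) By compactness it suffices to treat $x\in B(x_0,r)$ and $y\notin B(x_0,4r)$, where $B(x_0,4r)$ is a small relatively compact ball. Extend $w(t,x)=p_t(x,y)$ by zero for $t\le0$. It is a non-negative solution of the heat equation in $\R\times B(x_0,4r)$. The interior gradient estimate and the parabolic Harnack inequality give
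\[|\nabla w(t,x)|\le C\sup_{[t-1,t]\times B(x_0,2r)}w\le Cw(t',x),\qquad t+1\le t'\le t+3,\]
with $C$ independent of $t$ and $y$. For $t\ge1$ take $t'=t+1$, and for $0<t<1$ average over $t'\in[2,3]$. Multiplying by $t^{\alpha-1}$ and integrating, we obtain $|\nabla_xG(x,y)|\le CG(x,y)$.
\end{proof}

Part (b) is a form of the local Harnack inequality mentioned in \cite[Remark 4.2]{GHS}. For an approach through the extension problem, see Stinga and Zhang \cite{SZ}.

Fix $0\le\varphi\in C_c(M)$ with $\varphi\not\equiv0$, and put
\[m=G\varphi,\qquad\norm\nu=\int_Mm\,d\nu=\int_M\varphi\,G\nu\,d\mu\quad(\nu\ge0).\]
The function $m$ is positive and continuous. Let $K$ be compact. Integrating (b) along paths shows that $G(x,y)$ is comparable to $m(y)$ for $x\in K$ and $y$ outside a large compact set. Together with (a), this gives, for $x\in K$,
\begin{equation}\label{eq-m}
m\le C_KG(x,\cdot),\qquad G(x,y)\le C_{K,s}\,m(y)\ \text{ if }d(x,y)\ge s,\qquad G\one_K\le C_Km .
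\end{equation}
Consequently $G\nu\not\equiv\infty$ if and only if $\norm\nu<\infty$, and then
\begin{equation}\label{eq-L1}
\int_KG\nu\,d\mu\le C_K\norm\nu .
\end{equation}
Also, if $\norm f<\infty$ and $f$ is locally bounded in $O$, then so is $Gf$.

Finally we justify the last claim of Remark \ref{rem-def}. Let $0\le\zeta\in C_c^\infty(M)$. The function $F=(-\Delta)^\alpha\zeta$ is bounded, and it is non-positive off $\supp\zeta$. Hence $GF_+\le Cm$. From $\int_0^TQ_tF\,dt=\zeta-Q_T\zeta$ and transience we get $GF_-=GF_+-\zeta$. Fubini's theorem now gives $\int F\,G\nu\,d\mu=\int\zeta\,d\nu$ whenever $\norm\nu<\infty$.

\section{Potential theoretic tools}\label{sect-tools}

\begin{definition}
A measurable function $f\ge0$ is \emph{regular} if it is locally bounded in $O$, $0<\norm f<\infty$, and
\[D(f):=f-\theta\,(Gf)^q\ge0\quad\text{a.e.}\]
\end{definition}

The first lemma reduces matters to regular functions. The concave truncation in its proof is taken from Brezis and Cabr\'e \cite{BC} and Grigor'yan and Verbitsky \cite{GV}.

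\begin{lemma}\label{lem-reg}
Every supersolution is a limit in $L^1_{\rm loc}(M)$ of potentials of regular functions.
\end{lemma}

\begin{proof}
Let $v$ be a supersolution with defect $\omega$, and set $f_t=\theta v^q+Q_t\omega$. As $t\downarrow0$, we have $GQ_t\omega=\int_t^\infty Q_s\omega\,ds\uparrow G\omega$. Hence $Gf_t\uparrow v$ and $f_t\ge\theta(Gf_t)^q$. So it suffices to approximate supersolutions $u=Gf$ in which $f$ is a function.

For $k\ge1$ let $\Phi(s)=(s^{1-q}+k^{1-q})^{-1/(q-1)}$. This function is increasing and concave, $\Phi(s)\le\min\{s,k\}$, and $\Phi'(s)=(\Phi(s)/s)^q$. Put $w=\Phi(u)$. By Jensen's inequality and concavity, $Q_tw\le\Phi(Q_tu)\le w$. Where $u<\infty$ we also have
\[w-Q_tw\ge\Phi'(u)(u-Q_tu)=\Phi'(u)\int_0^tQ_sf\,ds .\]
Since $w$ is bounded, $\int_0^TQ_s(w-Q_tw)\,ds\le\int_0^tQ_sw\,ds\le tw$ for every $T$. Therefore
\[G\Bigl(\Phi'(u)\,\frac1t\int_0^tQ_sf\,ds\Bigr)\le w .\]
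Approximate $f$ from below by functions in $L^2$, and use the strong continuity of $Q_s$ and a diagonal argument. This gives a sequence $t\to0$ along which $\liminf t^{-1}\int_0^tQ_sf\,ds\ge f$ a.e. By Fatou's lemma, $G(\Phi'(u)f)\le w$.

Now set $f_k=\min\{\Phi'(u)f,\ \theta w^q+k\}$. Since $\Phi'(u)f\ge\theta\Phi'(u)u^q=\theta w^q$ and $Gf_k\le w$, we have
\[\theta(Gf_k)^q\le\theta w^q\le f_k\le\theta k^q+k .\]
Thus $f_k$ is regular. Finally $f_k\uparrow f$ a.e., so $Gf_k\uparrow u$.
\end{proof}

The second lemma concentrates a small mass near a point. It is the only place where \eqref{cond-q} is used. Fix an exponent $\gamma$ with $1/n<\gamma<1/\beta$.

\begin{lemma}\label{lem-block}
Assume \eqref{cond-q}. There are $C_0,c_1>0$, depending only on $n,\alpha,q$, with the following property. For every compact $K\subset O$ and every $b>0$ there are $a_0,s_0>0$ such that, whenever $x\in K$ and $0<a<a_0$, there is a bounded function $\nu\ge0$ vanishing outside $B=B(x,a^\gamma)$ with $\int\nu\,d\mu=a$ and
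\begin{gather}
G\nu(y)\le C_0\,a\,d(x,y)^{-\beta}\quad\text{if }d(x,y)\le s_0,\label{eq-b1}\\
\nu\ge\theta\,(b+G\nu)^q\quad\text{in }B,\label{eq-b2}\\
\int_B(G\nu)^q\,d\sigma\ge c_1a .\label{eq-b3}
\end{gather}
\end{lemma}

\begin{proof}
Choose $s_0$ so small that, within distance $4s_0$ of $x$, the kernel $G$ and the volumes of balls agree with their Euclidean values up to a factor $2$, and $\theta$ agrees with $\theta(x)$ up to a factor $2$. Write $R=a^\gamma$ and $\varrho(y)=d(x,y)$. As $a\to0$,
\begin{equation}\label{eq-small}
\mu(B)=o(a),\qquad aR^{-\beta}=o(1).
\end{equation}
With $C_0$ to be fixed below, put
\[\nu=2^{q+1}\theta(x)\bigl[b^q+(C_0a)^q(r+\varrho)^{-\beta q}\bigr]\one_B,\qquad0<r\le R .\]
For $r=R$ the integral of $\nu$ is $o(a)$, by \eqref{eq-small}. As $r\to0$ it tends to infinity, because $\beta q\ge n$. Choose $r$ so that it equals $a$.

If $y\in B$, then $\nu\ge2^{-\beta q}\nu(y)$ on the ball with centre $x$ and radius $\max\{r,\varrho(y)\}$. Hence $\nu\le Ca(r+\varrho)^{-n}$, with $C=C(n,\alpha,q)$. Now let $\varrho(y)\le s_0$, and split the integral $G\nu(y)$ at distance $(r+\varrho(y))/2$ from $y$. In the near part $r+\varrho\ge(r+\varrho(y))/2$, and the far part has mass at most $a$. This gives
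\[G\nu(y)\le C'a\,(r+\varrho(y))^{-\beta},\]
where $C'=C'(n,\alpha,q)$ does not depend on $C_0$. Take $C_0=C'$. Then \eqref{eq-b1} holds, and so does \eqref{eq-b2}, because $\theta(b+G\nu)^q\le2^{q+1}\theta(x)(b^q+(G\nu)^q)$.

Let $B'\subset B$ be the concentric ball that carries half of the mass of $\nu$. On $B\setminus B'$ we have $G\nu\ge ca\varrho^{-\beta}$, and therefore
\[\theta(G\nu)^q\ge c\bigl(\nu-2^{q+1}\theta(x)b^q\bigr),\qquad c=c(n,\alpha,q).\]
Integrating over $B\setminus B'$ and using \eqref{eq-small}, we obtain \eqref{eq-b3}.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{sect-main}

We may assume $c_1<1$ in Lemma \ref{lem-block}. One step of the iteration is as follows.

\begin{proposition}\label{prop-step}
Assume \eqref{cond-q}. Let $f$ be regular, let $\epsilon\in(0,1)$, and let $U$ be a non-empty open set. Then there is a regular function $f'$ such that
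\begin{gather*}
Gf'\ge(1-\epsilon)Gf,\qquad\norm{f'}\le\norm f,\qquad\esssup_UGf'\ge1/\epsilon,\\
\norm{D(f')}\le(1-c_1/2)\norm{D(f)}+\epsilon .
\end{gather*}
\end{proposition}

\begin{proof}
Multiplying $f$ by a constant slightly smaller than $1$, we may assume that $D(f)>0$ a.e. Put $u=Gf$. Choose a compact set $K\subset O$ that contains a ball lying in $U$, and such that $g=D(f)\one_K$ satisfies $\norm g\ge\frac12\norm{D(f)}$. Let $K'\subset O$ be a compact neighbourhood of $K$. The function $g$ is bounded, and $u$ is bounded above and below by positive constants on $K'$. Set $b=2\sup_{K'}u$.

\smallskip
\textbf{Step 1.} \emph{Concentration of the defect.} For small $h>0$, take a maximal $h$-separated set $\{x_i\}\subset K$ and a Borel partition $K=\bigcup K_i$ with $K_i\subset B(x_i,h)$. Put $a_i=\int_{K_i}g\,d\mu\le Ch^n$, and omit the indices with $a_i=0$. Let $\nu_i$ and $B_i=B(x_i,a_i^\gamma)$ be given by Lemma \ref{lem-block}. Since $\gamma>1/n$, the radii are $o(h)$, so the balls $B_i$ are disjoint and lie in $K'$.

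Fix $\delta\in(0,1)$. We claim that for small $h$
\begin{equation}\label{eq-claim}
\Bigl|\sum_{i:\,y\notin B_i}G\nu_i(y)-Gg(y)\Bigr|\le\delta u(y)\qquad\text{for all }y\in M.
\end{equation}
Fix a small $s>0$, and let $h\ll s$. Suppose first that $d(x_i,y)\ge s$. By Lemma \ref{lem-green}(b), the function $G(\cdot,y)$ varies on $B(x_i,h)$ by a factor at most $1+C_sh$. The functions $\nu_i$ and $g\one_{K_i}$ have the same mass. Hence these indices contribute at most $C_sh\,Gg(y)\le C_sh\,u(y)$ to the left side of \eqref{eq-claim}.

Indices with $d(x_i,y)<s$ occur only if $y\in K'$. For them, $\sum G(g\one_{K_i})(y)\le Cs^{2\alpha}$. By \eqref{eq-b1}, those with $d(x_i,y)\ge2h$ satisfy
\[\sum G\nu_i(y)\le C\sum h^nd(x_i,y)^{-\beta}\le Cs^{2\alpha}.\]
A bounded number of indices have $d(x_i,y)<2h$. Each of these with $y\notin B_i$ contributes at most $C_0a_i^{1-\gamma\beta}=o(1)$. Since $u$ is bounded below on $K'$, we obtain \eqref{eq-claim} by choosing first $s$ and then $h$.

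\smallskip
\textbf{Step 2.} \emph{The new supersolution.} Put $\tilde f=f-g+\sum\nu_i$ and $\tilde u=G\tilde f$. Then $\tilde f\ge\theta u^q+\sum\nu_i$, and \eqref{eq-claim} says that
\begin{equation}\label{eq-two}
(1-\delta)u\le\tilde u-\sum_i\one_{B_i}G\nu_i\le(1+\delta)u .
\end{equation}
Outside the balls $B_i$ we get $\theta\tilde u^q\le(1+\delta)^q\tilde f$. In $B_i$, inequality \eqref{eq-b2} gives $\theta\tilde u^q\le\nu_i\le\tilde f$. Therefore
\[f'=\lambda\tilde f,\qquad\lambda=(1+\delta)^{-q/(q-1)},\]
is regular, and $Gf'\ge\lambda(1-\delta)u$. Since $m$ is continuous, $\norm{\tilde f}\to\norm f$ as $h\to0$. Thus $\norm{f'}\le\norm f$ for small $h$.

\smallskip
\textbf{Step 3.} \emph{The gain.} By \eqref{eq-two}, $\tilde u^q\ge(1-\delta)^qu^q+\sum\one_{B_i}(G\nu_i)^q$. Using \eqref{eq-b3} and the continuity of $m$, we find that as $h\to0$
\[\norm{D(f')}=\norm{f'}-\lambda^q\norm{\theta\tilde u^q}\le\norm f-\lambda^q\Bigl((1-\delta)^q\norm{\theta u^q}+c_1\norm g\Bigr)+o(1).\]
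As $\delta\to0$, the main term on the right tends to $\norm{D(f)}-c_1\norm g\le(1-c_1/2)\norm{D(f)}$.

Finally, for small $h$ one of the balls $B_i$ lies in $U$. By \eqref{eq-b3} and \eqref{eq-small},
\[\esssup_{B_i}\,(G\nu_i)^q\ge c_1a_i/\sigma(B_i)\to\infty\qquad(h\to0).\]
So all four assertions hold if we choose first $\delta$ and then $h$ small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By Remark \ref{rem-def}, the first assertion follows from the second. By Lemma \ref{lem-reg}, it suffices to approximate $u_0=Gf_0$ with $f_0$ regular.

Let $U_0,U_1,\dots$ be balls such that every non-empty open set contains infinitely many of them. Fix $\epsilon\in(0,1)$, and set $\epsilon_k=2^{-k-1}\epsilon$. Define $f_{k+1}$ by applying Proposition \ref{prop-step} to $f_k$, $\epsilon_k$ and $U_k$. Put $u_k=Gf_k$. Then $\norm{f_k}\le\norm{f_0}$ and $\norm{D(f_k)}\to0$.

The products $\pi_k=\prod_{j<k}(1-\epsilon_j)$ decrease to a limit that is at least $1-\epsilon$, and the sequence $u_k/\pi_k$ is non-decreasing. Hence $u_k$ converges everywhere to a lower semi-continuous function $u$, and
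\begin{equation}\label{eq-lim}
u\ge(1-\epsilon)u_k\quad\text{for all }k,\qquad\int\varphi u\,d\mu\le\norm{f_0}.
\end{equation}
By \eqref{eq-L1}, $u$ is finite a.e., and $GD(f_k)\to0$ in $L^1_{\rm loc}$. By monotone convergence, $G(u_k^q\sigma)\to G(u^q\sigma)$ everywhere. Passing to the limit in
\[u_k=G(u_k^q\sigma)+GD(f_k),\]
we see that $u$ is a positive solution of \eqref{eq-int}.

By \eqref{eq-lim}, $\esssup_{U_k}u\ge(1-\epsilon)/\epsilon_k$. So $u$ is essentially unbounded on every non-empty open set. Since $\int\varphi u_0\,d\mu=\norm{f_0}$, \eqref{eq-lim} also gives
\[\int\varphi\,|u-u_0|\,d\mu\le\int\varphi\bigl(u-(1-\epsilon)u_0\bigr)\,d\mu+\epsilon\norm{f_0}\le2\epsilon\norm{f_0}.\]
As $\varphi$ and $\epsilon$ are arbitrary, the proof is complete.
\end{proof}

\section{Proofs of Theorem \ref{thm-vol} and Corollary \ref{cor-ric}}\label{sect-vol}

Let $M$ be complete and non-compact and satisfy (VD) and (PI). Then $(-\Delta)^\alpha$ is transient if and only if $R_o(1)<\infty$. In the transient case, for any $q>1$, the two conditions in Theorem \ref{thm-vol}(2) are necessary and sufficient for the \emph{inequality} \eqref{ineq-int} to have a positive solution when $\alpha<1$ \cite[Theorem 1.3]{GHS}. When $\sigma=\mu$, the same is true of \eqref{cond-vol}, by \cite[Theorem 1.4]{GHS} for $\alpha<1$ and by \cite{GSV} for $\alpha=1$.

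\begin{proof}[Proof of Theorem \ref{thm-vol}]
Integrating over $[r/2,r]$ shows that \eqref{cond-vol} implies
\begin{equation}\label{eq-growth}
\mu(B(o,r))\ge cr^{2\alpha q/(q-1)}\qquad(r\ge2).
\end{equation}
Hence \eqref{cond-vol} implies transience. So does the existence of a positive solution. Both assertions now follow from Theorem \ref{thm-main} and the results just quoted.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-ric}]
Non-negative Ricci curvature implies (VD), (PI) and $\mu(B(o,r))\le Cr^n$. A solution of the equation solves the inequality, so \eqref{cond-vol} is necessary. Conversely, \eqref{cond-vol} and \eqref{eq-growth} give $2\alpha q/(q-1)\le n$. This is \eqref{cond-q}, so Theorem \ref{thm-vol} applies.
\end{proof}

\section{Solutions of finite energy}\label{sect-energy}

We treat the two cases of Theorem \ref{thm-energy} together. Let $I(x)=c_{n,\alpha}|x|^{-\beta}$ and $I\nu=I*\nu$. In case (i), $\Omega=\R^n$ and $G=I$. In case (ii), $G$ is the Dirichlet Green operator of $\Omega$, and functions are extended by zero outside $\Omega$. In this section, $c$ and $C$ depend only on $n$ and $\alpha$.

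We call a bounded function $u=Gf$ \emph{admissible} if $f$ is a non-zero finite measure on $\Omega$ and the defect $\omega=f-u^q\,dx$ is non-negative. We then write
\[\delta(u)=\omega(\Omega),\qquad E(u)=\int u^{q+2}\,dx .\]

Let $B$ be a closed ball with centre $x$ and radius $\ell$, such that $2B\subset\Omega$. Let $g_B$ be the Green function of the interior of $2B$, extended by zero, and let $P_B(z,\cdot)$ be its harmonic measure. The latter is a probability measure. The classical formulas for these objects (see \cite{BGR} for $\alpha<1$) give, for $z\in B$,
\begin{gather}
G(\cdot,z)=g_B(\cdot,z)+GP_B(z,\cdot),\qquad cP_B(x,\cdot)\le P_B(z,\cdot)\le CP_B(x,\cdot),\label{eq-R1}\\
c\le\frac{g_B(y,z)}{I(y-z)\,(2-|y-x|/\ell)^\alpha}\le C\quad\text{if }|y-x|<2\ell,\label{eq-R2}\\
I(y-z)-C\ell^{-\beta}\le g_B(y,z)\quad\text{if }y\in B.\label{eq-R3}
\end{gather}
Moreover, $g_B(y,z)\le I(y-z)$ everywhere.

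We need a smoothing kernel and a family of peaks. Both are constructed in Appendix \ref{app}.

\begin{lemma}\label{lem-kernel}
There is a smooth radial probability density $\eta$ such that $k=I-I\eta$ is non-negative and supported in the closed unit ball, and
\[\eta+|\nabla\eta|\le C(1+|x|)^{-n-2\alpha},\qquad\norm{k(\cdot+z)-k}_{L^1}\le C|z|^\alpha\quad(|z|\le1).\]
If $\alpha=1$, then $\eta$ is also supported in the closed unit ball.
\end{lemma}

\begin{lemma}\label{lem-profile}
For every $N\ge C$ there are a measure $\nu_N$ and a number $\Lambda\in[c,CN]$ such that $U=I\nu_N$ satisfies
\begin{gather}
\nu_N(\R^n)\le C,\qquad U\le\min\{1,\,C(1+|x|)^{-\beta}\},\label{eq-P1}\\
\nu_N\ge\Lambda e^{-N(1-U)}\,dx\quad\text{on }\{U>1/2\},\label{eq-P2}\\
\Lambda\,\bigl|\{U\ge1-1/N\}\bigr|\ge c .\label{eq-P3}
\end{gather}
\end{lemma}

In case (i) put $C_\Omega=1$. In case (ii) choose $C_\Omega\ge1$ such that, for every $t\ge1$, at most $C_\Omega t^n$ disjoint balls of radius larger than $1/t$ can have their centres in $\Omega$. The next proposition is the quantitative counterpart of Proposition \ref{prop-step}. The essential point is that $c_0$ does not depend on $\kappa$.

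\begin{proposition}\label{prop-energy}
There is $c_0=c_0(n,\alpha)\in(0,1)$ such that the following holds for all $\kappa\in(0,1/2)$, $\epsilon>0$ and $q\ge q_0(n,\alpha,\kappa,\epsilon)$. Let $u=Gf$ be admissible, with $u\le t$ for some $t\ge1$. In case (ii) assume that $\dist(\supp\omega,\partial\Omega)>4/t$. Then there is an admissible $u'=Gf'$ with $u'\le(1+2\kappa)t$, $f'(\Omega)=f(\Omega)$ and
\begin{gather}
\delta(u')\le(1-c_0)\,\delta(u)+\epsilon t^{-2}\bigl(E(u)+C_\Omega\bigr),\label{eq-delta}\\
\int(u'^q-u^q)_+\,dx\le C\delta(u).\label{eq-plus}
\end{gather}
In case (ii), both $u'-u$ and the defect of $u'$ are supported within distance $3/t$ of $\supp\omega$.
\end{proposition}

\begin{proof}
We write $\varepsilon_q$ for any quantity bounded by $C_\kappa e^{-c_\kappa q}$, where $c_\kappa,C_\kappa>0$ depend only on $n,\alpha,\kappa$. Positive powers of such quantities, and their products with powers of $q$, are of the same kind. The exponent $q$ is assumed large throughout.

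Replace $u$ by $t^{-1}u(\varsigma\,\cdot)$, where $\varsigma=t^{-(q-1)/2\alpha}$. This preserves admissibility, in the rescaled domain. It divides masses, and also the quantity $t^{-2}E(u)$, by
\[t^q\varsigma^n=t^{1-(q-1)\beta/2\alpha}\le t^{-n-2}.\]
The length $1/t$ becomes $d_0=1/(t\varsigma)\ge1$. So we may assume $u\le1$, and in place of \eqref{eq-delta} it suffices to prove
\begin{equation}\label{eq-goal}
\delta(u')\le(1-c_0)\,\delta(u)+\varepsilon_q\bigl(E(u)+C_\Omega t^n\bigr).
\end{equation}

\smallskip
\textbf{Step 1.} \emph{Smoothing the defect.} Let $\rho=q^{-1/\alpha}$, $\eta_\rho=\rho^{-n}\eta(\cdot/\rho)$ and $k_\rho=\rho^{-\beta}k(\cdot/\rho)$. Note that $\norm{k_\rho}_{L^1}=Cq^{-2}$. Put
\[\bar f=u^q+\omega*\eta_\rho,\qquad\bar u=G\bar f=u-\omega*k_\rho .\]
Then $0\le\bar u\le u$, so $\bar u$ is admissible. The total mass is unchanged, and
\[\delta(\bar u)=\delta(u)+\int(u^q-\bar u^q)\le(1+C/q)\,\delta(u).\]
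Since $\omega*k_\rho\le1$, every ball of radius $c\rho$ has $\omega$-measure at most $C\rho^\beta$. Hence $\omega*\eta_\rho\le C\rho^{-2\alpha}$, and $\bar f\le Cq^2$.

We have $\bar u=\bar u*\eta_\rho+\bar f*k_\rho$ at all points, at distance more than $\rho$ from $\partial\Omega$ in case (ii). By Lemma \ref{lem-kernel}, this gives $|\bar u(y)-\bar u(x)|\le C(|y-x|/\rho)^\alpha$ when $x$ lies in the support of the defect of $\bar u$ and $|y-x|\le\rho$.

It suffices to prove \eqref{eq-goal} and \eqref{eq-plus} with $\bar u$ in place of $u$, since the factor $1+C/q$ is absorbed by decreasing $c_0$. We now drop the bars and write $\delta=\delta(u)$, $E=E(u)$. Thus $\omega$ is a function, and
\begin{equation}\label{eq-reg}
\omega\le Cq^2,\qquad|u(y)-u(x)|\le Cq|y-x|^\alpha\quad(x\in\supp\omega,\ |y-x|\le\rho).
\end{equation}

\smallskip
\textbf{Step 2.} \emph{Selection of balls.} Put $T=1+\kappa$. For $x\in\supp\omega$ define
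\[a=T-u(x)\in[\kappa,T],\qquad N=qa/T .\]
Take $\nu_N,U,\Lambda$ from Lemma \ref{lem-profile}, and define $r$ and $\tau$ by
\begin{equation}\label{eq-r}
r^{2\alpha}=\frac{a\Lambda}{2T^q},\qquad\tau=ar^\beta .
\end{equation}
Then $r\le\varepsilon_q$ and $\tau\le\varepsilon_q$, while $\inf_x\tau>0$. Let $C_1=C_1(n,\alpha)$ be a large constant, to be fixed in Step 3. If $\delta\le C_1\sup_x\tau$, then $\delta\le\varepsilon_q$ and we take $u'=u$.

Otherwise, for each $x$ choose a closed ball $B$ with centre $x$ and radius $\ell$ such that $\omega(B)=C_1\tau$. By \eqref{eq-reg}, $\tau\le Cq^2\ell^n$. Hence
\begin{equation}\label{eq-sep}
(r/\ell)^n\le Cq^2r^{2\alpha}/a\le\varepsilon_q .
\end{equation}
The radii are bounded when $x$ ranges over a bounded set. Apply the Besicovitch covering theorem to a bounded subset of $\supp\omega$ of mass at least $\delta/2$. We obtain pairwise disjoint balls $B_i$ with $\sum\omega(B_i)\ge c\delta$. They are finite in number, since $\inf\tau>0$.

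Let $A=8+4\beta/\alpha$. Discard the balls that violate
\begin{equation}\label{eq-good}
\int_{B_i}u^{q+2}\,dx\le q^{-A}.
\end{equation}
In case (ii) also discard those with $\ell_i>d_0$. At most $q^AE+C_\Omega t^n$ balls are discarded. The remaining ones satisfy $2B_i\subset\Omega$ and
\begin{equation}\label{eq-sum}
c\delta-\varepsilon_q(E+C_\Omega t^n)\le C_1\sum_i\tau_i\le\delta .
\end{equation}

\smallskip
\textbf{Step 3.} \emph{The perturbation in one ball.} Fix one of these balls $B$, with centre $x$, and omit the index. Write $U_r=U((\cdot-x)/r)$. Let $\nu^0$ be the rescaled copy of $\nu_N$ for which $I\nu^0=aU_r$. By \eqref{eq-P1}, \eqref{eq-P2} and \eqref{eq-r}, its mass is at most $C\tau$, and
\begin{equation}\label{eq-top}
\nu^0\ge2T^qe^{-N(1-U_r)}\,dy\quad\text{on }\{U_r>1/2\}.
\end{equation}
Put $h(y)=C_2\tau(r+|y-x|)^{-\beta}$, with $C_2=C_2(n,\alpha)$ chosen so that $aU_r\le h/2$. Note that $h\le C$.

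Let $B^0$ be the ball with centre $x$ and radius $r_1=q^{3/\beta}r$. By \eqref{eq-sep}, $B^0\subset\frac12B$. Also $\{U_r>1/2\}\subset B^0$. By \eqref{eq-reg} and the definition of $h$,
\begin{equation}\label{eq-B0}
|u-u(x)|\le\varepsilon_q\ \text{ in }B^0,\qquad h(y)\le Cq^{-3}\Bigl(\frac{r_1}{|y-x|}\Bigr)^\beta\ \text{ outside }B^0.
\end{equation}
Define
\[V=q\,(1+2\kappa/3)^{q-1}\one_{B^0}+q\,(u+h)^{q-1}\one_{B\setminus B^0}.\]
We claim that
\begin{equation}\label{eq-kato}
IV\le Cq^{-3}\quad\text{in }\R^n.
\end{equation}
The potential of the first term is at most $Cq(1+2\kappa/3)^qr_1^{2\alpha}\le\varepsilon_q$, by \eqref{eq-r}. For the second term, distinguish whether $h\le u/q$ or not to get
\[(u+h)^{q-1}\le e\,u^{q-1}+(2qh)^{q-1}.\]
Outside $B^0$ we have $(2qh)^{q-1}\le(r_1/|y-x|)^n$, by \eqref{eq-B0}. So the potential of this part is at most $Cr_1^{2\alpha}\le\varepsilon_q$. For the remaining part, split the kernel at distance $s=q^{-2/\alpha}$. Bound the near part using $u\le1$. Bound the far part by \eqref{eq-good} and H\"older's inequality with exponents $\frac{q+2}{q-1}$ and $\frac{q+2}3$. This gives
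\[I(u^{q-1}\one_B)\le Cs^{2\alpha}+Cq^{-A/2}s^{-\beta}\le Cq^{-4},\]
which proves \eqref{eq-kato}.

For all $y,z$ we have
\[I(y-z)\,h(z)\le Ch(y)\bigl(I(y-z)+I(x-z)\bigr).\]
Indeed, either $r+|z-x|\ge\frac12(r+|y-x|)$ or $|y-z|\ge\frac12(r+|y-x|)$. Hence \eqref{eq-kato} yields $I(Vh)\le Cq^{-3}h$. Also $\int Vh\le C\tau\,IV(x)\le\tau$. Thus the measure $\nu=\nu^0|_B+Vh\,dy$ is carried by $B$ and satisfies
\begin{equation}\label{eq-nu}
\nu(B)\le C\tau,\qquad I\nu\le h,\qquad I\nu\le aU_r+Cq^{-3}.
\end{equation}
Now set
\[\phi=\int_Bg_B(\cdot,z)\,(\nu-\omega)(dz),\qquad\lambda=\int_BP_B(z,\cdot)\,(\omega-\nu)(dz).\]
By \eqref{eq-R1}, $\phi$ is the potential of the signed measure $\nu-\omega|_B+\lambda$, whose total mass is zero. Recall that $\omega(B)=C_1\tau$, and that the constants in \eqref{eq-nu} do not depend on $C_1$. If $C_1$ is large, then $\lambda\ge0$, by \eqref{eq-R1}. Moreover, for $\ell<|y-x|<2\ell$, \eqref{eq-R2} and \eqref{eq-nu} give
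\[\phi(y)\le(C-cC_1)\,\tau\ell^{-\beta}(2-|y-x|/\ell)^\alpha .\]
So we can fix $C_1=C_1(n,\alpha)$ such that
\begin{equation}\label{eq-sign}
\lambda\ge0,\qquad\phi\le0\ \text{ outside }B,\qquad\phi\le I\nu\ \text{ everywhere}.
\end{equation}

\smallskip
\textbf{Step 4.} \emph{The new supersolution.} Let $\nu_i,\phi_i,\lambda_i$ be the objects of Step 3 for the ball $B_i$, and put
\[u'=u+\sum_i\phi_i=Gf',\qquad f'=f+\sum_i(\nu_i-\omega|_{B_i}+\lambda_i).\]
Then $f'(\Omega)=f(\Omega)$. Since the balls are disjoint, $f'\ge u^q\,dy+\sum\nu_i$. We claim that $u'\le1+2\kappa$ and
\begin{equation}\label{eq-pay}
(u'^q-u^q)_+\,dy\le\sum_i\nu_i .
\end{equation}
By \eqref{eq-sign}, $u'\le u$ outside the balls, and $u'\le u+I\nu$ in $B=B_i$. In $B$ there are three cases.
\begin{itemize}
\item In $B\setminus B^0$ we have $u'\le u+h\le1+2\kappa$, and $u'^q-u^q\le q(u+h)^{q-1}h=Vh$.
\item In $B^0\cap\{U_r\le1/2\}$, \eqref{eq-B0} and \eqref{eq-nu} give
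\[u'\le u(x)+a/2+Cq^{-3}\le1+2\kappa/3 .\]
Since $u'-u\le h$, again $u'^q-u^q\le Vh$.
\item In $\{U_r>1/2\}$ we have
\[u'\le u(x)+aU_r+Cq^{-3}=T\Bigl(1-\frac Nq(1-U_r)\Bigr)+Cq^{-3}.\]
Hence $u'\le1+2\kappa$ and $u'^q\le2T^qe^{-N(1-U_r)}$, and \eqref{eq-top} applies.
\end{itemize}
This proves the claim, so $u'$ is admissible. Inequality \eqref{eq-plus} follows from \eqref{eq-pay}, \eqref{eq-nu} and \eqref{eq-sum}. In case (ii), $\phi_i$ and $\lambda_i$ are supported in $2B_i$, and $\rho+2\ell_i\le3d_0$. This gives the assertion about supports.

\smallskip
\textbf{Step 5.} \emph{The loss.} Let $\psi=\sum_i\int_{B_i}g_{B_i}(\cdot,z)\,\omega(dz)$, so that $u'\ge u-\psi$. For $z\in B_i$, the function $g_{B_i}(y,z)$ vanishes when $|y-z|>3\ell_i$. Therefore $\psi\le C\sum_{j\in\mathbb Z}\psi_j$, where
\[\psi_j(y)=2^{-j\beta}\sum_{i:\,6\ell_i\ge2^j}\omega\bigl(B_i\cap B(y,2^j)\bigr).\]
At most $C$ disjoint balls of radius at least $2^j/6$ can meet $B(y,2^j)$. With $\tau_*=\max\tau_i\le\varepsilon_q$, we obtain
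\[\psi_j\le C\min\{q^22^{2\alpha j},\ \tau_*2^{-j\beta}\},\qquad\int\psi_j\le C2^{2\alpha j}\delta .\]
Splitting the sum over $j$ where $2^{jn}=\tau_*$ gives
\begin{equation}\label{eq-psi}
\norm\psi_\infty\le Cq^2\tau_*^{2\alpha/n}\le\varepsilon_q .
\end{equation}
Let $p=2n/\beta$. The same bounds give $\int\psi_j^p\le C2^{-jn}\delta$ for $j\ge0$, and $\int\psi_j^p\le Cq^{2p}2^{2\alpha jp}\delta$ for $j<0$. By Minkowski's inequality, $\int\psi^p\le Cq^{2p}\delta$. Distinguishing whether $u\ge\psi^{1/4}$ or not, we have
\[u^{q-1}\psi\le u^{q+2}\psi^{1/4}+\psi^{(q+3)/4}.\]
For large $q$ we have $(q+3)/4\ge p+1$. Using \eqref{eq-psi}, we conclude that
\begin{equation}\label{eq-loss}
q\int u^{q-1}\psi\,dy\le\varepsilon_q(E+\delta).
\end{equation}

\smallskip
\textbf{Step 6.} \emph{The gain.} In the notation of Step 3, let $S=\{U_r\ge1-1/N\}\subset B^0$. By \eqref{eq-R3} and the bound on the mass of $\nu^0$,
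\[\int_Bg_B(y,z)\,\nu(dz)\ge aU_r(y)-C\tau\ell^{-\beta}\qquad(y\in S).\]
By \eqref{eq-sep}, $\tau\ell^{-\beta}\le\varepsilon_q$. Together with \eqref{eq-B0} and \eqref{eq-psi}, this shows that on $S$
\[u'\ge u(x)+a(1-1/N)-\varepsilon_q=T(1-1/q)-\varepsilon_q .\]
Hence $u'^q-u^q\ge T^q/5$ on $S$. By \eqref{eq-P3} and \eqref{eq-r},
\[\int_S(u'^q-u^q)\,dy\ge cT^qr^n/\Lambda\ge c\tau .\]
Everywhere else, convexity gives $u'^q-u^q\ge-qu^{q-1}\psi$. Since the total mass is conserved, \eqref{eq-loss} yields
\[\delta(u')=\delta-\int(u'^q-u^q)\,dy\le\delta-c\sum_i\tau_i+\varepsilon_q(E+\delta).\]
Inserting \eqref{eq-sum} proves \eqref{eq-goal}, with a constant $c_0$ that depends only on $n$ and $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-energy}]
Choose $\kappa\in(0,1/2)$ with $(1-c_0)(1+2\kappa)^2\le1-c_0/2$. The number $\epsilon$ will be fixed below in terms of $n$ and $\alpha$, and this determines $q_0$. We also require $\beta q_0>n$.

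There are admissible functions $u_0=Gf_0$ with $f_0(\Omega)$ arbitrarily small. In case (i) take $f_0=s(1+|x|)^{-\beta q}$ with $s>0$ small; then $u_0\le Cs(1+|x|)^{-\beta}$. In case (ii) fix a non-zero function $0\le\xi\in C_c(\Omega)$, and solve $u_0=G(u_0^q+s\xi)$ for small $s$ by the contraction principle in $L^\infty$. Its defect $s\xi$ has compact support.

Put $t_k=(1+2\kappa)^kt_0$, where $t_0\ge\max\{1,\sup u_0\}$. In case (ii) take $t_0$ so large that $\sum_k4/t_k<\dist(\supp\xi,\partial\Omega)$. Repeated use of Proposition \ref{prop-energy} gives admissible functions $u_k=Gf_k\le t_k$ with $f_k(\Omega)=f_0(\Omega)$. Write $\delta_k=\delta(u_k)$. By \eqref{eq-plus} and the mean value theorem,
\begin{equation}\label{eq-moment}
\int u_{k+1}^{q+j}\le\int u_k^{q+j}+C_3t_k^j\delta_k\qquad(j=1,2),
\end{equation}
with $C_3=C_3(n,\alpha)$. Put $y_k=t_k^2\delta_k$ and $e_k=E(u_k)+C_\Omega$. Then \eqref{eq-delta} and \eqref{eq-moment} give
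\[y_{k+1}\le(1-c_0/2)\,y_k+4\epsilon e_k,\qquad e_{k+1}\le e_k+C_3y_k .\]
Hence $Z_k=e_k+2C_3c_0^{-1}y_k$ satisfies $Z_{k+1}\le(1+8C_3c_0^{-1}\epsilon)Z_k$. Fix $\epsilon=\kappa c_0/(8C_3)$. Then $y_k\le C(1+\kappa)^kZ_0$, and therefore
\[\sum_kt_k\delta_k=\sum_ky_k/t_k<\infty .\]
By \eqref{eq-moment} with $j=1$, the integrals $\int u_k^{q+1}$ are bounded.

Since $\int(u_{k+1}^q-u_k^q)=\delta_k-\delta_{k+1}$, inequality \eqref{eq-plus} gives
\[\int|u_{k+1}^q-u_k^q|\le C\delta_k+\delta_{k+1}.\]
So $u_k$ converges in $L^q$ to a function $u\ge0$, and $f_k\to u^q\,dx$ in total variation. The operator $G$ is continuous from finite measures to $L^1_{\rm loc}$. It follows that
\[u=G(u^q),\qquad\int u^q\,dx=f_0(\Omega)>0,\qquad\int u^{q+1}\,dx<\infty,\]
where the last assertion uses Fatou's lemma. In particular $u>0$.

The function $u^q$ has finite energy, since $\int u^q\,G(u^q)=\int u^{q+1}$. By \cite[Theorem 1.5.4]{FOT}, its potential $u$ lies in the extended Dirichlet space, which is $\dot H^\alpha(\R^n)$ in case (i) and $H_0^1(\Omega)$ in case (ii). By the same theorem, $u$ satisfies the equation weakly against every test function in that space. In case (ii), $u=u_0$ near $\partial\Omega$. Finally, $\int u^q$ can be made arbitrarily small, so there are infinitely many such solutions.
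\end{proof}

\appendix
\section{Proofs of two lemmas from Section \ref{sect-energy}}\label{app}

\begin{proof}[Proof of Lemma \ref{lem-kernel}]
Let $\Phi$ be a smooth, concave, non-decreasing function on $[0,\infty)$ with $\Phi(s)=s$ for $s\le c_{n,\alpha}$ and $\Phi$ constant for $s\ge2c_{n,\alpha}$. Put
\[U_0=\Phi(I),\qquad k=I-U_0,\qquad\eta=(-\Delta)^\alpha U_0 .\]
The function $U_0$ is smooth, and it equals its maximum near the origin. The function $k$ is non-negative, integrable and supported in the closed unit ball. We have $(-\Delta)^\alpha k=\delta_0-\eta$.

If $\alpha=1$, then $\eta=-\Phi''(I)|\nabla I|^2\ge0$, and this vanishes outside the unit ball. If $\alpha<1$ and $x\ne0$, then $(-\Delta)^\alpha I(x)=0$, so
\[\eta(x)=c\int\frac{\Phi(I(x))+\Phi'(I(x))\,(I(y)-I(x))-\Phi(I(y))}{|x-y|^{n+2\alpha}}\,dy>0\]
by concavity. Also $\eta(0)>0$, since $0$ is a maximum point of $U_0$. For $|x|>2$ we have $\eta(x)=c\int k(y)|x-y|^{-n-2\alpha}\,dy$, which gives the decay of $\eta$ and $\nabla\eta$. In both cases, taking Fourier transforms shows that $\int\eta=1$ and $I\eta=U_0$.

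Finally, $k\le C|x|^{-\beta}$ and $|\nabla k|\le C|x|^{-\beta-1}$. Splitting the integral at $|x|=2|z|$ gives
\[\norm{k(\cdot+z)-k}_{L^1}\le C|z|^{2\alpha}+C|z|\int_{|z|}^2s^{2\alpha-2}\,ds\le C|z|^\alpha .\qedhere\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-profile}]
Let $U_0$ and $\eta$ be as above.

If $\alpha<1$, take $\nu_N=\eta/U_0(0)$ for every $N$. Then $U=U_0/U_0(0)$ equals $1$ on a ball. The continuous positive function $\nu_N$ has a positive minimum $\Lambda$ on the compact set $\{U\ge1/2\}$. Properties \eqref{eq-P1}--\eqref{eq-P3} follow.

Let $\alpha=1$, and write $B_R=B(0,R)$. The function $V_0=2U_0/U_0(0)$ equals $2$ on a ball $B_{r_0}$. Fix $R>1$ such that $V_0\le1/4$ outside $B_R$. For a small constant $s=s(n)>0$, put
\[W(x)=1-\frac2N\log\cosh\frac{sNx_1}2,\qquad\Lambda=\frac{s^2N}2,\qquad w=-\Delta W .\]
Direct computation gives
\[w=\Lambda e^{-N(1-W)},\qquad1-s|x_1|\le W\le1,\qquad\int_\R w\,dx_1=2s .\]
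Integrating first over the hyperplanes $\{x_1=\text{const}\}$, we find that $I(w\one_{B_R})\le CsR$. Choose $s$ so that $CsR\le1/8$ and $2sR\le1/4$.

Set $V_1=V_0+I(w\one_{B_R})$. This is a bounded continuous potential of a measure of mass at most $C$ carried by $\overline{B_R}$. Hence $V_1\le C(1+|x|)^{-\beta}$. We have $V_1\le3/8$ outside $B_R$ and $W\ge3/4$ in $B_{2R}$. So we may define
\[U=\min\{W,V_1\}\ \text{ in }B_{2R},\qquad U=V_1\ \text{ outside }B_R .\]
This function is superharmonic, and it agrees with $V_1$ outside $B_R$. Thus $U=I\nu_N$ for a measure $\nu_N$ of the same mass, and \eqref{eq-P1} holds.

In $B_R$ we have $-\Delta W\ge w$ and $-\Delta V_1\ge w$. The same inequality holds for their minimum, so $\nu_N\ge w\ge\Lambda e^{-N(1-U)}$ there. Since $\{U>1/2\}\subset B_R$, this proves \eqref{eq-P2}. Finally, $U=W\ge1-1/N$ on $B_{r_0}\cap\{|x_1|\le1/(sN)\}$. For large $N$ this set has measure at least $c/N$, which proves \eqref{eq-P3}.
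\end{proof}

\begin{thebibliography}{99}
\bibitem{ACGW} W. Ao, H. Chan, M. d. M. Gonz\'alez, J. Wei, \emph{Existence of positive weak solutions for fractional Lane--Emden equations with prescribed singular sets}, Calc. Var. Partial Differential Equations 57 (2018), 149.
\bibitem{BGR} R. M. Blumenthal, R. K. Getoor, D. B. Ray, \emph{On the distribution of first hits for the symmetric stable processes}, Trans. Amer. Math. Soc. 99 (1961), 540--554.
\bibitem{BC} H. Brezis, X. Cabr\'e, \emph{Some simple nonlinear PDE's without solutions}, Boll. Unione Mat. Ital. (8) 1-B (1998), 223--262.
\bibitem{Cha} I. Chavel, \emph{Eigenvalues in Riemannian geometry}, Academic Press, 1984.
\bibitem{CL} C.-C. Chen, C.-S. Lin, \emph{Existence of positive weak solutions with a prescribed singular set of semilinear elliptic equations}, J. Geom. Anal. 9 (1999), 221--246.
\bibitem{Che} H. Cheng, \emph{Volume criteria for nonexistence of positive fractional Lane--Emden supersolutions}, arXiv:2611.39714.
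\bibitem{DS} C. De Lellis, L. Sz\'ekelyhidi, \emph{The Euler equations as a differential inclusion}, Ann. of Math. 170 (2009), 1417--1436.
\bibitem{FOT} M. Fukushima, Y. Oshima, M. Takeda, \emph{Dirichlet forms and symmetric Markov processes}, 2nd ed., De Gruyter, 2011.
\bibitem{GiS} B. Gidas, J. Spruck, \emph{Global and local behavior of positive solutions of nonlinear elliptic equations}, Comm. Pure Appl. Math. 34 (1981), 525--598.
\bibitem{GS} A. Grigor'yan, Y. Sun, \emph{On nonnegative solutions of the inequality $\Delta u+u^\sigma\le0$ on Riemannian manifolds}, Comm. Pure Appl. Math. 67 (2014), 1336--1352.
\bibitem{GSV} A. Grigor'yan, Y. Sun, I. Verbitsky, \emph{Superlinear elliptic inequalities on manifolds}, J. Funct. Anal. 278 (2020), 108444.
\bibitem{GV} A. Grigor'yan, I. Verbitsky, \emph{Pointwise estimates of solutions to nonlinear equations for nonlocal operators}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 20 (2020), 721--750.
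\bibitem{GHHS} Q. Gu, L. Hao, X. Huang, Y. Sun, \emph{Flow decomposition, Green testing, and Lane--Emden inequalities on weighted graphs}, arXiv:2604.24932.
\bibitem{GHS} Q. Gu, X. Huang, Y. Sun, \emph{Sharp criteria for nonlocal elliptic inequalities on manifolds}, arXiv preprint, April 2023.
\bibitem{KV} N. J. Kalton, I. E. Verbitsky, \emph{Nonlinear equations and weighted norm inequalities}, Trans. Amer. Math. Soc. 351 (1999), 3441--3497.
\bibitem{MP} R. Mazzeo, F. Pacard, \emph{A construction of singular solutions for a semilinear elliptic equation using asymptotic analysis}, J. Differential Geom. 44 (1996), 331--370.
\bibitem{MS} S. Modena, L. Sz\'ekelyhidi, \emph{Non-uniqueness for the transport equation with Sobolev vector fields}, Ann. PDE 4 (2018), 18.
\bibitem{Mo} J. Moser, \emph{A Harnack inequality for parabolic differential equations}, Comm. Pure Appl. Math. 17 (1964), 101--134.
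\bibitem{Pa1} F. Pacard, \emph{Existence and convergence of positive weak solutions of $-\Delta u=u^{n/(n-2)}$ in bounded domains of $\R^n$, $n\ge3$}, Calc. Var. Partial Differential Equations 1 (1993), 243--265.
\bibitem{Pa2} F. Pacard, \emph{Partial regularity for weak solutions of a nonlinear elliptic equation}, Manuscripta Math. 79 (1993), 161--172.
\bibitem{Po} S. I. Pohozaev, \emph{Eigenfunctions of the equation $\Delta u+\lambda f(u)=0$}, Soviet Math. Dokl. 6 (1965), 1408--1411.
\bibitem{QS} Y. Qin, Y. Sun, \emph{Integral volume criteria for semilinear and quasilinear Liouville theorems on complete manifolds}, arXiv:2610.22803.
\bibitem{Ri} T. Rivi\`ere, \emph{Everywhere discontinuous harmonic maps into spheres}, Acta Math. 175 (1995), 197--226.
\bibitem{SY} R. Schoen, S.-T. Yau, \emph{Conformally flat manifolds, Kleinian groups and scalar curvature}, Invent. Math. 92 (1988), 47--71.
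\bibitem{SZ} P. R. Stinga, C. Zhang, \emph{Harnack's inequality for fractional nonlocal equations}, Discrete Contin. Dyn. Syst. 33 (2013), 3153--3170.
\end{thebibliography}

\end{document}
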